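# Gravity–capillary waves at the bounded-curvature threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the gravity–capillary water wave system, with an arbitrary bottom and surface dimension $d\ge2$, is locally well-posed in $H^{s+1/2}\times H^s$ for every $s>\frac32+\frac d2$. Uniqueness is unconditional. This answers a question of de Poyferré and Nguyen for $d\ge2$. The main step is a Strichartz estimate with any gain $\mu<\frac12$, an exponent which is optimal for that estimate. The best previous gain below the Lipschitz threshold was $\mu<\frac37$.

## 1. Introduction

### 1.1. The problem

Fix a connected open set $\mathcal O\subset\mathbb R^d\times\mathbb R$. We say that $\eta:\mathbb R^d\to\mathbb R$ has *depth* $h_0>0$ if $\{y>\eta(x)-h_0\}\subset\mathcal O$. The fluid occupies $\Omega(\eta)=\mathcal O\cap\{y<\eta(x)\}$. The bottom may be irregular or absent.

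Let $\phi$ minimize $\int_{\Omega(\eta)}|\nabla_{x,y}\phi|^2$ among functions with trace $\psi$ on the surface. Put
$$(V,B)=\nabla_{x,y}\phi|_{y=\eta},\qquad G(\eta)\psi=B-V\cdot\nabla\eta .$$
The Zakharov–Craig–Sulem system for $U=(\eta,\psi)$, with gravity $\mathsf g>0$, is
$$\partial_t\eta=G(\eta)\psi,\qquad
\partial_t\psi=-\mathsf g\eta+\operatorname{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\frac{|V|^2+B^2}{2}+B\,G(\eta)\psi .\tag{1.1}$$

Let $C^r$ denote the Hölder–Zygmund spaces, and set
$$\mathcal H^s=H^{s+1/2}\times H^s,\qquad \mathcal C^r=C^{r+1/2}\times C^r,\qquad \|\cdot\|_s=\|\cdot\|_{\mathcal H^s}.$$
A *solution in $L^\infty\mathcal H^s$* is a distributional solution in that space with uniformly positive depth.

### 1.2. Previous results

Local well-posedness in $\mathcal H^s$ is known for $s>2+\frac d2-\mu$ with the following values of $\mu$.

| | $d=1$ | $d\ge2$ |
|---|---|---|
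| Alazard–Burq–Zuily [ABZ1] | $0$ | $0$ |
| de Poyferré–Nguyen [PN2] | $3/20$ | $3/10$ |
| Nguyen [N1] | $1/4$ | |
| Ai [Ai] | $3/14$ | $3/7$ |
| Wan [W] (infinite depth, a low norm small) | $1/2$ | |

In [PN1, question (Q)], de Poyferré and Nguyen ask whether the Cauchy problem is solvable for all $s>\frac32+\frac d2$, that is, with $\mu=\frac12$. This is the range in which Sobolev embedding bounds the curvature of the surface. For $d=2$ the problem is raised again in [N1]. The Strichartz estimate with gain $\frac12$ was known for much smoother solutions, namely $s>\frac52+\frac d2$ [N2].

### 1.3. New results

Put $\mu_1=\frac14$ and $\mu_d=\frac12$ for $d\ge2$. Call $(p,q)$ *admissible* if $2\le p,q\le\infty$, $\frac2p+\frac dq=\frac d2$ and $(p,q)\ne(2,\infty)$. The principal symbol of the system is
$$\gamma(t,x,\xi)=\Big(|\xi|^2-\frac{(\nabla\eta\cdot\xi)^2}{1+|\nabla\eta|^2}\Big)^{3/4}.$$

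**Theorem A.** *Let $d\ge1$, $0<\varepsilon<1$, $\sigma\in\mathbb R$, and $I=[0,T]$ with $T\le1$. Let $\eta$ and $V$ be real, with*
$$\|\eta\|_{L^\infty C^{2+\varepsilon}}+\|\partial_t\eta\|_{L^2C^{1+\varepsilon}}+\|V\|_{L^2W^{1,\infty}}\le A.\tag{1.2}$$
*Suppose $\partial_tu+T_V\cdot\nabla u+iT_\gamma u=f$ on $I$. Then, for admissible $(p,q)$ and $\mu<1/p$,*
$$\sup_j2^{j(\sigma-1/p)}\|\Delta_ju\|_{L^pL^q}+\|u\|_{L^pC^{\sigma-d/2+\mu}}
\le C\big(\|u\|_{L^\infty H^\sigma}+\|f\|_{L^1H^{\sigma-1/2}}\big),$$
*where $C$ depends only on $A$ and the exponents. In particular, for every $\mu<\mu_d$,*
$$\|u\|_{L^2C^{\sigma-d/2+\mu}}\le C\big(\|u\|_{L^\infty H^\sigma}+\|f\|_{L^1H^{\sigma-1/2}}\big).\tag{1.3}$$

**Theorem B.** *Let $s>2+\frac d2-\mu_d$. For $d\ge2$ this means $s>\frac32+\frac d2$. Given $M_0,h_0>0$, let $\mathcal D$ be the set of $U_0\in\mathcal H^s$ with $\|U_0\|_s\le M_0$ and depth $3h_0$. There is $T>0$ such that:*

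1. *Each $U_0\in\mathcal D$ gives a solution $U\in C([0,T];\mathcal H^s)$ of (1.1) with depth $h_0$. It belongs to $L^2([0,T];\mathcal C^r)$ for every $r<s-\frac d2+\mu_d$.*
2. *This is the only solution in $L^\infty\mathcal H^s$ with datum $U_0$.*
3. *The map $U_0\mapsto U$ is continuous from $\mathcal D$ to $C([0,T];\mathcal H^s)$. It is Lipschitz when data and solutions are measured in $H^1\times H^{1/2}$.*

For three-dimensional fluids, the threshold is $s>27/10$ in [PN2], $s>18/7$ in [Ai], and $s>5/2$ here. Unlike [PN2, N1], we need no Strichartz norm in the uniqueness class. We do not lower the existence threshold when $d=1$.

The hypotheses of Theorem A differ from those of [PN2, Theorem 1.1]. We drop $\eta\in L^pC^{5/2}$, replace $W^{2,\infty}$ by $C^{2+\varepsilon}$, and add a bound on $\partial_t\eta$. We also measure $f$ in $H^{\sigma-1/2}$ instead of $H^{\sigma-9/10}$. Water waves satisfy these hypotheses, and the subprincipal term of [PN2] can be included in $f$. The next result shows that the change in the norm of $f$ is necessary, and that $\mu_d$ is optimal.

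**Proposition C.** *Take $\eta=0$.*

1. *If (1.3) holds for $V=0$ with $f$ measured in $L^\infty H^{\sigma-\theta}$, where $\frac12\le\theta\le1$, then $\mu\le\frac34-\frac\theta2$.*
2. *If (1.3) holds uniformly on bounded sets of $V\in L^\infty W^{1,\infty}$, even with $f$ measured in $L^\infty H^\sigma$, then $\mu\le\frac d4$.*

This concerns the linear estimate. We do not claim that (1.1) is ill-posed below our threshold.

### 1.4. Method and credits

We have $\gamma=|\xi|_g^{3/2}$, where $g_{ij}=\delta_{ij}+\partial_i\eta\,\partial_j\eta$ is the metric induced on the surface. The losses in [PN2, Ai] arise because $g$ is not $C^2$. However, by the Gauss equation, the curvature of $g$ involves only two derivatives of $\eta$. So $g$ should be $C^{2+\varepsilon}$ in better coordinates, as in the theory of harmonic coordinates [DK].

Section 2 constructs such coordinates globally, with control in time, from one linear paraproduct equation. They replace the arclength coordinate used for $d=1$ in [ABZ2, N1]. Section 3 treats metrics with two bounded derivatives. It uses semiclassical time intervals [BGT], a partition adapted to the coefficients [Ta, Ai], and rescaled wave packets [KoT, MMT, Ai].

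Section 5 proves a weak–strong stability estimate by the relative energy method (see [GLT] for Hamiltonian fluids, and [IPTT] for a related estimate without surface tension). Section 6 concludes with frequency envelopes [IT].

### 1.5. Notation

Let $0\le\vartheta\le1$ be smooth and radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $S_j=\vartheta(2^{-j}D)$, $\Delta_0=S_0$, and $\Delta_j=S_j-S_{j-1}$ for $j\ge1$. As in [PN2],
$$T_au=\sum_{k\ge0}(S_{k-3}a)(x,D)\varrho(D)\Delta_ku,$$
where $\varrho$ is smooth and radial, vanishes near $0$, and equals $1$ for $|\xi|\ge1$.

We use the following standard facts [BCD, M]. For $\rho>0$,
$$\begin{gathered}\|T_mf\|_{C^\rho}\lesssim\|m\|_{L^\infty}\|f\|_{C^\rho},\qquad
\|T_{\partial m}f\|_{C^\rho}\lesssim\|m\|_{L^\infty}\|f\|_{C^{\rho+1}},\\
\|mf-T_mf\|_{C^\rho}\lesssim\|m\|_{C^\rho}\|f\|_{L^\infty}.\end{gathered}\tag{1.4}$$
A symbol of order $\nu$ which is bounded in $x$ gives an operator of order $\nu$ on Sobolev and Zygmund spaces. If $a,b$ have orders $\nu,\nu'$ and are Lipschitz in $x$, then $T_aT_b-T_{ab}$ has order $\nu+\nu'-1$ on Sobolev spaces.

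## 2. Coordinates in which the metric gains a derivative

**Proposition 2.1.** *Assume (1.2). There are diffeomorphisms $\kappa(t,x)=x+k(t,x)$ of $\mathbb R^d$ with $\|\kappa'-I\|_{L^\infty}\le\frac15$ and*
$$\|k\|_{L^\infty C^{2+\varepsilon}}+\|\partial_tk\|_{L^2W^{1,\infty}}\le C(A),$$
*with the following property. The inverse metric in the new coordinates, defined by $\Lambda\circ\kappa=\kappa'g^{-1}\kappa'^{\,T}$, is uniformly positive definite and satisfies $\|\Lambda\|_{L^\infty W^{2,\infty}}\le C(A)$.*

*Proof.* The Christoffel symbols of $g$ are
$$\Gamma^l_{ij}=b^l\,\partial_{ij}\eta,\qquad b=\frac{\nabla\eta}{1+|\nabla\eta|^2}.$$
Put $\eta^\sharp=(1-S_{j_*})\eta$. At each time we solve
$$k^a=T_{m^a}\eta^\sharp,\qquad m^a=b\cdot\nabla\kappa^a=b^a+b\cdot\nabla k^a,\qquad 1\le a\le d.\tag{2.1}$$

We have $|b|\le\frac12$ and $\|\eta^\sharp\|_{C^{1+\varepsilon}}\lesssim2^{-j_*}A$. By (1.4), for $j_*=j_*(A)$ large, the linear map $k\mapsto T_{b\cdot\nabla k}\eta^\sharp$ has norm at most $\frac12$ on $C^{1+\varepsilon}$. So (2.1) has a unique solution. It is real and satisfies $\|k\|_{C^{1+\varepsilon}}\lesssim2^{-j_*}A$.

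Increasing $j_*$ gives $\|\kappa'-I\|_{L^\infty}\le\frac15$, so $\kappa$ is a global diffeomorphism. Using (2.1) and (1.4) again, $k$ is bounded in $C^{2+\varepsilon}$. Hence $m$ is bounded in $C^{1+\varepsilon}$.

Subtract (2.1) at two times, and absorb the term containing $\nabla(k(t)-k(t'))$. This gives
$$\|k(t)-k(t')\|_{C^{1+\varepsilon}}\lesssim\|b(t)-b(t')\|_{L^\infty}+\|\eta^\sharp(t)-\eta^\sharp(t')\|_{C^{1+\varepsilon}}
\lesssim\int_{t'}^t\|\partial_t\eta\|_{C^{1+\varepsilon}},$$
which proves the bound on $\partial_tk$.

Now consider the covariant Hessian
$$\Theta^a_{ij}=\partial_{ij}\kappa^a-\Gamma^l_{ij}\partial_l\kappa^a=\partial_{ij}k^a-m^a\partial_{ij}\eta .$$
By (2.1) and the Leibniz rule, omitting the index $a$,
$$\Theta_{ij}=\big(T_m\partial_{ij}\eta^\sharp-m\,\partial_{ij}\eta^\sharp\big)
+T_{\partial_im}\partial_j\eta^\sharp+T_{\partial_jm}\partial_i\eta^\sharp+T_{\partial_{ij}m}\eta^\sharp-m\,\partial_{ij}S_{j_*}\eta .$$
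Since $m\in C^{1+\varepsilon}$ and $\eta\in C^{2+\varepsilon}$, every term is bounded in $C^{1+\varepsilon}$ by (1.4). Compatibility of the Levi-Civita connection with $g$ gives
$$\partial_l\big(g^{ij}\partial_i\kappa^a\partial_j\kappa^c\big)=g^{ij}\big(\Theta^a_{li}\,\partial_j\kappa^c+\partial_i\kappa^a\,\Theta^c_{lj}\big).$$
The right side is bounded in the algebra $C^{1+\varepsilon}$. So $\Lambda\circ\kappa$ is bounded in $C^{2+\varepsilon}$. The first and second derivatives of $\kappa^{-1}$ are bounded, so $\Lambda$ is bounded in $W^{2,\infty}$. Uniform positivity follows from the bounds on $\kappa'$ and $\nabla\eta$. ∎

## 3. Metrics with two bounded derivatives

### 3.1. A first-order calculus

Let $0<h\le1$, and consider symbols $b(x,\xi)$ supported in a fixed ball in $\xi$. For $i=0,1$ put
$$|b|_i=\max_{|\beta|\le d+3}\sup_\xi\|\partial_\xi^\beta b(\cdot,\xi)\|_{W^{i,\infty}}.$$
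Write $\operatorname{Op}(b)=b(x,hD)$, and write $\operatorname{Op}^w(b)$ for the corresponding Weyl operator.

**Lemma 3.1.** *The following bounds hold in operator norm on $L^q$, $1\le q\le\infty$.*

(a) $\|\operatorname{Op}(b)\|\lesssim|b|_0$ *and* $\|\operatorname{Op}(b)-\operatorname{Op}^w(b)\|\lesssim h|b|_1$.

(b) $\|\operatorname{Op}(b)\operatorname{Op}(b')-\operatorname{Op}(bb')\|\lesssim h|b|_0|b'|_1$. *For a function $W(x)$,* $\|[\operatorname{Op}(b),W]\|\lesssim h|b|_0\|\nabla W\|_{L^\infty}$.

(c) *Let $\kappa$ be as in Proposition 2.1. Put $\kappa^*w=w\circ\kappa$ and $\tilde b(\kappa(x),\zeta)=b(x,\kappa'(x)^T\zeta)$. Then* $\|\operatorname{Op}(b)\kappa^*-\kappa^*\operatorname{Op}(\tilde b)\|\lesssim h|b|_0$.

*Proof.* The kernel of $\operatorname{Op}(b)$ is $h^{-d}\check b(x,\frac{x-x'}h)$, where
$$|\check b(x,Z)|+|\nabla_Z\check b(x,Z)|\lesssim|b|_0\langle Z\rangle^{-d-3},\qquad|\nabla_x\check b(x,Z)|\lesssim|b|_1\langle Z\rangle^{-d-3}.$$
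The Weyl kernel has $\frac{x+x'}2$ as its first argument. The kernel of the first difference in (b) is
$$h^{-2d}\int\check b\big(x,\tfrac{x-y}h\big)\Big[\check b'\big(y,\tfrac{y-x'}h\big)-\check b'\big(x,\tfrac{y-x'}h\big)\Big]dy .$$
The commutator kernel contains the factor $W(x')-W(x)$. Schur's test now gives (a) and (b).

For (c), the kernel of $\kappa^*\operatorname{Op}(\tilde b)(\kappa^*)^{-1}$ is
$$h^{-d}\,\check b\Big(x,\frac{\kappa'(x)^{-1}(\kappa(x)-\kappa(x'))}h\Big)\frac{\det\kappa'(x')}{\det\kappa'(x)}.$$
The quotient of determinants is $1+O(|x-x'|)$. Also,
$$\big|\kappa'(x)^{-1}(\kappa(x)-\kappa(x'))-(x-x')\big|\le\min\big(C|x-x'|^2,\tfrac12|x-x'|\big).$$
So this kernel differs from that of $\operatorname{Op}(b)$ by $O\big(|b|_0h^{1-d}\langle\frac{x-x'}h\rangle^{-d-1}\big)$. Schur's test applies again. ∎

### 3.2. A dispersive bound at unit scale

**Lemma 3.2.** *Let $a(\tau,z)$ be real, where $\tau\in[0,1]$ and $z=(x,\xi)\in\mathbb R^{2d}$. Suppose $a$ is the sum of a fixed quadratic polynomial in $\xi$ and an element of $L^1_\tau C_b^\infty$. Assume*
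$$\|\partial_z^\alpha a\|_{L^1L^\infty}\le C_\alpha\quad(|\alpha|\ge2),\qquad c\,I\le a_{\xi\xi}\le C_0I,\qquad\|(a_{x\xi},a_{xx})\|_{L^1L^\infty}\le\delta_1 .$$
*If $\delta_1$ is small in terms of $c$ and $C_0$, then the propagator of $i\partial_\tau=a^w(\tau,x,D)$ satisfies $\|\mathcal S(1,0)\|_{L^1\to L^\infty}\le C$. Here $C$ depends only on $d$ and the displayed constants.*

*Proof.* Let $z^\tau=(x^\tau,\xi^\tau)$ be the Hamilton flow starting at $z$. Let $(X,\Xi)$ be the difference of the trajectories starting at $(x,\xi)$ and $(x,\xi')$. Then
$$\dot X=P_1X+Q\,\Xi,\qquad\dot\Xi=P_2X+P_3\Xi,$$
with $cI\le Q\le C_0I$ and $\|P_i\|_{L^1}\lesssim\delta_1$. Gronwall's inequality gives $|X|+|\Xi|\lesssim|\xi-\xi'|$. It follows that $\Xi(\tau)=\xi-\xi'+O(\delta_1|\xi-\xi'|)$, and then that $X(1)\cdot(\xi-\xi')\ge(c-C\delta_1)|\xi-\xi'|^2$. Thus
$$|x^1(x,\xi)-x^1(x,\xi')|\ge\tfrac c2|\xi-\xi'|.\tag{3.1}$$

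Let $\varphi_0$ be the $L^2$-normalized Gaussian, and put $\pi(z)f(y)=e^{i\xi\cdot y}f(y-x)$. Write
$$\mathcal S(\tau,0)\pi(z)\varphi_0=e^{i\theta(\tau)}\pi(z^\tau)\varphi(\tau).$$
By Hamilton's equations, for a suitable real $\theta$ with $\theta(0)=0$, we have $i\partial_\tau\varphi=r^w\varphi$, where
$$r(\tau,z')=a(\tau,z^\tau+z')-a(\tau,z^\tau)-\nabla a(\tau,z^\tau)\cdot z'.$$
The form of $a$ ensures that $\varphi(\tau)$ is a Schwartz function. We bound its seminorms uniformly in $z$.

Put $\|\varphi\|_{(N)}=\sum\|Z\varphi\|_{L^2}$, where $Z$ ranges over products of at most $N$ of the operators $y_i,D_i$. The commutator $[Z,r^w]$ is a linear combination of terms $(\partial^\alpha r)^wZ'$, where $|\alpha|\ge1$ and $Z'$ has at most $N-|\alpha|$ factors.

For $|\alpha|\ge2$, the operator $(\partial^\alpha r)^w$ is bounded on $L^2$ by the Calderón–Vaillancourt theorem. For $|\alpha|=1$, write
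$$\partial^\alpha r=\sum_lz'_l\,r_l,\qquad r_l(z')=\int_0^1(\partial_l\partial^\alpha r)(\lambda z')\,d\lambda .$$
All derivatives of $r_l$ are bounded. Moreover, $(z_l'r_l)^w-r_l^w(z_l')^w$ is a constant multiple of the quantization of a first derivative of $r_l$.

Altogether, $\|[Z,r^w]\varphi\|_{L^2}\le n_N(\tau)\|\varphi\|_{(N)}$ with $\|n_N\|_{L^1}\lesssim_N1$. Since $r^w$ is symmetric, Gronwall's inequality bounds $\|\varphi(1)\|_{(N)}$ for each $N$. In particular,
$$|\mathcal S(1,0)\pi(z)\varphi_0(y)|\lesssim\langle y-x^1(z)\rangle^{-d-1}.$$

Finally, $f=(2\pi)^{-d}\int\langle f,\pi(z)\varphi_0\rangle\,\pi(z)\varphi_0\,dz$. Hence
$$|\mathcal S(1,0)f(y)|\lesssim\int(|f|*\varphi_0)(x)\int\langle y-x^1(x,\xi)\rangle^{-d-1}d\xi\,dx .$$
By (3.1), the set $\{\xi:|y-x^1(x,\xi)|\le R\}$ has diameter $O(R)$. So the inner integral is bounded, and the lemma follows. ∎

### 3.3. The frequency-localized estimate

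**Proposition 3.3.** *Let $\Lambda\in L^\infty(I;W^{2,\infty})$ be real, symmetric and uniformly positive definite, and put $\tilde\gamma=(\Lambda\xi\cdot\xi)^{3/4}$. Let $W\in L^2(I;W^{1,\infty})$ be real. Suppose $w$ has spectrum in $\{\frac15\le h|\xi|\le5\}$ and solves*
$$\partial_tw+W\cdot\nabla w+i\tilde\gamma(t,x,D)w=F,\qquad\|w\|_{L^\infty L^2}+h^{1/2}\|F\|_{L^1L^2}\le N.$$
*Then $\|w\|_{L^pL^q}\lesssim h^{-1/p}N$ for admissible $(p,q)$. The constant depends only on the exponents and the stated bounds for $\Lambda$ and $W$.*

*Proof.* **Step 1: a globally convex symbol.** Let $\Lambda^\flat$ be the convolution of $\Lambda$ in $x$ with a nonnegative even mollifier at scale $h^{1/2}$. Then
$$|\Lambda-\Lambda^\flat|\lesssim h,\qquad|\partial_x^\alpha\Lambda^\flat|\lesssim h^{-(|\alpha|-2)_+/2}.$$
Put $\gamma^\flat=(\Lambda^\flat\xi\cdot\xi)^{3/4}$. On compact subsets of $\{\xi\ne0\}$, the same bounds hold for $\tilde\gamma-\gamma^\flat$, for $\gamma^\flat$, and for their $\xi$-derivatives. On such sets $\gamma^\flat_{\xi\xi}$ is uniformly positive definite.

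Let $Q=2\delta(1+|\xi|^2)$, with $\delta>0$ so small that $\gamma^\flat-Q\ge\delta$ for $\frac15\le|\xi|\le5$. Choose a smooth convex $\Psi$ with $\Psi(\lambda)=0$ for $\lambda\le-\delta$ and $\Psi(\lambda)=\lambda$ for $\lambda\ge\delta$. Set
$$a_0=Q+\Psi(\gamma^\flat-Q).$$
Then $a_0=\gamma^\flat$ for $\frac15\le|\xi|\le5$, and $a_0=Q$ for small and for large $|\xi|$. Since $0\le\Psi'\le1$,
$$\partial_\xi^2a_0\ge(1-\Psi')\,\partial^2_\xi Q+\Psi'\,\partial_\xi^2\gamma^\flat\ge2cI$$
for some $c>0$.

Fix a real $\chi_1\in C_c^\infty$ equal to $1$ for $|\xi|\le5$. At times when $h^{1/2}\|W(t)\|_{L^\infty}\le c_1$, let $W^\flat$ be the mollification of $W$ at scale $h^{1/2}$. At other times put $W^\flat=0$. Define
$$a=a_0+h^{1/2}\,W^\flat\cdot\xi\,\chi_1(\xi),\qquad n(t)=1+\|W(t)\|_{W^{1,\infty}}.$$
For a small fixed $c_1$ we have $a_{\xi\xi}\ge cI$, and
$$|\partial_\xi^\beta a|\lesssim1\quad(|\beta|\ge2),\qquad
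|\partial_x^\alpha\partial_\xi^\beta a|\lesssim n(t)\,h^{-(|\alpha|-2)_+/2}\quad(|\alpha|\ge1).\tag{3.2}$$

At both kinds of times, $\|W-W^\flat\|_{L^\infty}\lesssim h^{1/2}n(t)^2$. We also have $n^2\in L^1$ and $\|\nabla w\|_{L^2}\lesssim h^{-1}N$. The spectral support of $w$ and Lemma 3.1(a) therefore give
$$\partial_tw+ih^{-3/2}\operatorname{Op}^w(a)w=F_1,\qquad\|F_1\|_{L^1L^2}\lesssim h^{-1/2}N.$$
Here we used that the two quantizations of $Q$ coincide. Let $\mathcal S(t_1,t_0)$ be the unitary propagator of this equation.

**Step 2: dispersion on short intervals.** Let $J\subset I$ be an interval with $\int_Jn\le\delta_0h^{1/2}$, where $\delta_0\le1$ is a small constant. For $t_0<t_1$ in $J$, put $\ell=h^{-1/2}(t_1-t_0)\le1$.

Suppose first that $\ell\ge h$. Rescale by $t=t_0+h^{1/2}\ell\tau$ and $x=\sqrt{h\ell}\,X$. The symbol becomes
$$a_*(\tau,X,\Xi)=\frac\ell h\,a\big(t,\sqrt{h\ell}\,X,\sqrt{h/\ell}\,\Xi\big).$$
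Its $\Xi$-Hessian is $a_{\xi\xi}$. More generally,
$$\partial_X^\alpha\partial_\Xi^\beta a_*=\frac\ell h(h\ell)^{|\alpha|/2}(h/\ell)^{|\beta|/2}\,\partial_x^\alpha\partial_\xi^\beta a .$$
Let $|\alpha|+|\beta|\ge2$. By (3.2), this derivative is $O(1)$ if $\alpha=0$ and $O(\ell\,n(t))$ if $\alpha\ne0$. Since $\int_0^1\ell\,n\,d\tau\le\delta_0$, Lemma 3.2 applies when $\delta_0$ is small. Undoing the scaling gives
$$\|\chi_1(hD)\mathcal S(t_1,t_0)\chi_1(hD)\|_{L^1\to L^\infty}\lesssim(h\ell)^{-d/2}=\big(h^{1/2}|t_1-t_0|\big)^{-d/2}.$$
For $\ell<h$ this bound follows from Bernstein's inequality and unitarity. For $t_1<t_0$ it follows by taking adjoints.

By the Keel–Tao theorem [KT], a uniform $L^2$ bound and a dispersive bound $K|t_1-t_0|^{-d/2}$ imply the admissible $L^pL^q$ estimates with constant $CK^{1/2-1/q}$. Here $K\simeq h^{-d/4}$. Since $w=\chi_1(hD)w$, Duhamel's formula yields
$$\|w\|_{L^p(J;L^q)}\lesssim h^{-1/(2p)}\big(N+\|F_1\|_{L^1(J;L^2)}\big).\tag{3.3}$$

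**Step 3: summation.** The measure
$$\big(\delta_0^{-1}h^{-1/2}n(t)+N^{-1}\|F_1(t)\|_{L^2}\big)\,dt$$
has mass $O(h^{-1/2})$ on $I$. Split $I$ into $O(h^{-1/2})$ intervals of mass at most $1$. On each of them, (3.3) gives the bound $Ch^{-1/(2p)}N$. Summing in $\ell^p$ completes the proof. ∎

## 4. Proofs of Theorem A and Proposition C

### Proof of Theorem A

Bounded values of $j$ are handled by Bernstein's inequality. So let $h=2^{-j}$ be small in terms of $A$. Put
$$v=\Delta_ju,\qquad N=h^\sigma\big(\|u\|_{L^\infty H^\sigma}+\|f\|_{L^1H^{\sigma-1/2}}\big).$$

**Step 1: localization.** Let $a$ be homogeneous of degree $\nu$ in $\xi$ and Lipschitz in $x$. By spectral supports,
$$\Delta_jT_au=\Delta_j\sum_{|k-j|\le2}(S_{k-3}a)(x,D)\Delta_ku .$$
Replace $S_{k-3}a$ by $a$ using Lemma 3.1(a), and then apply Lemma 3.1(b). This gives
$$\|\Delta_jT_au-a(x,D)v\|_{L^2}\lesssim h^{1-\nu+\sigma}\|u\|_{H^\sigma},$$
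with a constant linear in the $W^{1,\infty}$ seminorms of $a$. Taking $a=\gamma$ and $a=iV\cdot\xi$, we find
$$\partial_tv+V\cdot\nabla v+i\gamma(t,x,D)v=O_{L^1L^2}(h^{-1/2}N),\qquad\|v\|_{L^\infty L^2}\lesssim N.$$

**Step 2: change of variables.** Take $\kappa$ and $\Lambda$ from Proposition 2.1, and let $\tilde\gamma=(\Lambda\zeta\cdot\zeta)^{3/4}$. Define $w$ and $W$ by
$$v=w\circ\kappa,\qquad W\circ\kappa=\partial_t\kappa+\kappa'V.$$
Then $\|W\|_{L^2W^{1,\infty}}\le C(A)$ and $\gamma(x,\kappa'(x)^T\zeta)=\tilde\gamma(\kappa(x),\zeta)$.

Choose $\chi_0\in C_c^\infty(\{\frac13<|\xi|<3\})$ equal to $1$ for $\frac12\le|\xi|\le2$, so that $v=\chi_0(hD)v$. The transformed symbol $\tilde\chi_0$ is Lipschitz in space and supported in $\{\frac14\le|\zeta|\le4\}$. Lemma 3.1(c) gives
$$\partial_tw+W\cdot\nabla w+ih^{-3/2}\operatorname{Op}(\tilde\gamma\tilde\chi_0)w=O_{L^1L^2}(h^{-1/2}N),\tag{4.1}$$
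$$\|w-\operatorname{Op}(\tilde\chi_0)w\|_{L^q}\lesssim h\|w\|_{L^q}\qquad(2\le q\le\infty).\tag{4.2}$$

**Step 3: a second localization.** Let $P=\chi(hD)$, where $\chi\in C_c^\infty(\{\frac15<|\zeta|<5\})$ equals $1$ for $\frac14\le|\zeta|\le4$. By (4.2) and Lemma 3.1(b), $\|w-Pw\|_{L^q}\lesssim h\|w\|_{L^q}$. Hence, for small $h$,
$$\|v\|_{L^q}\lesssim\|w\|_{L^q}\le2\|Pw\|_{L^q}.$$
The same two facts give the following chain, in which $\equiv$ means equality up to $O_{L^2}(hN)$:
$$P\operatorname{Op}(\tilde\gamma\tilde\chi_0)w\equiv\operatorname{Op}(\tilde\gamma\tilde\chi_0)w\equiv\operatorname{Op}(\tilde\gamma\chi)\operatorname{Op}(\tilde\chi_0)w\equiv\operatorname{Op}(\tilde\gamma\chi)w=h^{3/2}\tilde\gamma(y,D)Pw .$$
Also $\|\nabla w\|_{L^2}\lesssim\|\nabla v\|_{L^2}\lesssim h^{-1}N$, so $\|[P,W]\cdot\nabla w\|_{L^2}\lesssim\|\nabla W\|_{L^\infty}N$.

Applying $P$ to (4.1) now shows that $Pw$ satisfies the hypotheses of Proposition 3.3, with $CN$ in place of $N$. Therefore $\|\Delta_ju\|_{L^pL^q}\lesssim h^{-1/p}N$.

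Bernstein's inequality then gives $\|\Delta_ju\|_{L^pL^\infty}\lesssim h^{-d/2+1/p}N$. This can be summed in $j$ when $\mu<1/p$. To get (1.3), take $p=4$ if $d=1$, and $p>2$ close to $2$ if $d\ge2$. ∎

### Proof of Proposition C

(1) Let $\hat u_0$ be the indicator function of $\{\lambda\le|\xi|\le\lambda+\lambda^{\theta-1/2}\}$, and put $u=e^{-it\lambda^{3/2}}u_0$. Then $\|f\|_{H^{\sigma-\theta}}\lesssim\|u\|_{H^\sigma}$, while
$$\|u\|_{L^\infty}/\|u\|_{L^2}\simeq\lambda^{d/2-3/4+\theta/2}.$$
Let $\lambda\to\infty$.

(2) For $|\zeta|\le\lambda^{1/2}/4$, Taylor's formula gives
$$|\lambda e_1+\lambda^{1/2}\zeta|^{3/2}=\lambda^{3/2}+\tfrac32\lambda\zeta_1+\lambda^{1/2}Q(\zeta)+O(|\zeta|^3),$$
where $Q$ is a fixed positive definite quadratic form. Choose a real $b\in C_c^\infty$ such that $Q(D)+b$ has a negative eigenvalue $\nu$. A corresponding eigenfunction $\varphi$ is a Schwartz function. Put $Y=\lambda^{1/2}(x-\frac32\lambda^{1/2}te_1)$ and
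$$V=\lambda^{-1/2}b(Y)e_1,\qquad u=e^{i\lambda x_1-it(\lambda^{3/2}+\nu\lambda^{1/2})}\big(\vartheta(8\lambda^{-1/2}D)\varphi\big)(Y).$$

Then $V$ is bounded in $L^\infty W^{1,\infty}$, so $\|(T_V-V)\cdot\nabla u\|_{L^2}\lesssim\|u\|_{L^2}$. In $(\partial_t+V\cdot\nabla+i|D|^{3/2})u$, the terms of sizes $\lambda^{3/2}$, $\lambda$ and $\lambda^{1/2}$ cancel, up to a rapidly decaying error from the cutoff. Hence $\|f\|_{L^2}\lesssim\|u\|_{L^2}$.

Both $u$ and $f$ have frequencies comparable to $\lambda$, and $\|u\|_{L^\infty}/\|u\|_{L^2}\simeq\lambda^{d/4}$. Letting $\lambda\to\infty$ gives $\mu\le d/4$. ∎

## 5. Weak–strong stability in the energy space

From now on $s$ is as in Theorem B. Fix $0<\varepsilon<\frac12$ with $2+\varepsilon<s-\frac d2+\mu_d$. Then
$$s>2,\qquad H^{s+1/2}\subset C^{2+\varepsilon},\qquad H^{s-1}\subset C^{1/2+\varepsilon}.$$
Put
$$X=H^1\times H^{1/2},\qquad Y=X\cap\big(C^{1+\varepsilon}\times C^{1/2+\varepsilon}\big).$$
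A solution is called *smooth* if it is continuous with values in every $\mathcal H^\sigma$. In this section, constants depend on an upper bound $M$ for $\|U\|_s$ and on the depth.

By [ABZ3, Theorem 3.12], $\|G(\eta)\psi\|_{H^{s-1}}\le C$. Since $B=(\nabla\eta\cdot\nabla\psi+G(\eta)\psi)/(1+|\nabla\eta|^2)$ and $V=\nabla\psi-B\nabla\eta$, the same bound holds for $V$ and $B$. So any solution in $L^\infty\mathcal H^s$ is Lipschitz in time with values in $H^{s-1}\times H^{s-3/2}\subset X$. Interpolation between $L^\infty$ and $W^{2,\infty}$ then gives
$$\|\eta(t)-\eta(t')\|_{W^{1,\infty}}\le C|t-t'|^{1/2}.\tag{5.1}$$

Truncating the minimizer shows that $|\phi|\le\|\psi\|_{L^\infty}$. The boundary Schauder estimates [GT, Chapter 6], applied in balls of fixed radius, give
$$\|(V,B,G(\eta)\psi)\|_{C^{1+\varepsilon}}\le C\|\psi\|_{C^{2+\varepsilon}}.\tag{5.2}$$
Combining this with (1.1) and Moser's estimate for the curvature term, we get
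$$\|\partial_tU\|_Y\le C\big(1+\|U\|_{\mathcal C^{2+\varepsilon}}\big).\tag{5.3}$$

**Proposition 5.1.** *Given $M,h_0>0$, there are $\delta,C>0$ with the following property. Let $\eta_*$ have depth $h_0$ and satisfy $\|\eta_*\|_{H^{s+1/2}}\le M$. Put*
$$\mathcal B=\{U:\|U\|_s\le M,\ \|\eta-\eta_*\|_{W^{1,\infty}}\le\delta\}.$$
*Let $U_1,U_2$ be solutions on $[t_0,t_1]$ with values in $\mathcal B$, and suppose $U_1$ is smooth. Then*
$$\|(U_2-U_1)(t)\|_X\le C\exp\Big(C\int_{t_0}^t\big(1+\|U_1\|_{\mathcal C^{2+\varepsilon}}\big)\Big)\,\|(U_2-U_1)(t_0)\|_X .$$

The estimate requires no Strichartz norm of $U_2$.

*Proof.* We study the energy
$$\mathcal E(U)=K(U)+\int\Big(\sqrt{1+|\nabla\eta|^2}-1+\frac{\mathsf g}2\eta^2\Big)dx,\qquad K(U)=\frac12\int_{\Omega(\eta)}|\nabla_{x,y}\phi|^2 .$$

**Step 1: a fixed domain.** Let $\Omega_*=\{(x,z):(x,z+\eta_*(x))\in\Omega(\eta_*)\}$, which contains $\mathbb R^d\times(-h_0,0)$. Let $\Pi=\mathbb R^d\times(-h_0/2,0)$. For functions on $\Omega_*$, the symbol $\nabla$ denotes the full gradient.

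Define $E\zeta=\chi(z)e^{z^2\Delta}\zeta$, where $\chi$ is smooth, $\chi(0)=1$, and $\chi=0$ for $z\le-h_0/4$. Then
$$\begin{gathered}\|\nabla E\zeta\|_{L^\infty}\lesssim\|\zeta\|_{W^{1,\infty}},\qquad\|\nabla E\zeta\|_{C^\varepsilon}\lesssim\|\zeta\|_{C^{1+\varepsilon}},\\
\|\nabla E\zeta\|_{L^\infty_zL^2_x}\lesssim\|\zeta\|_{H^1},\qquad\|\nabla E\zeta\|_{L^2}\lesssim\|\zeta\|_{H^{1/2}}.\end{gathered}\tag{5.4}$$
The first three bounds hold because $e^{z^2\Delta}\zeta(x)$ is a Gaussian average in $x'$ of $\zeta(x+zx')$. The last follows from Plancherel's theorem.

Put $\rho=\eta_*+E(\eta-\eta_*)$. For small $\delta$ we have $|\partial_z\rho|\le\frac12$. Then $\Phi(x,z)=(x,z+\rho)$ is a bi-Lipschitz map from $\Omega_*$ onto $\Omega(\eta)$.

Let $\dot H^1_0$ be the space of functions on $\Omega_*$ with square-integrable gradient and zero trace at $z=0$. The function $v=\phi\circ\Phi$ minimizes
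$$L(\eta,v)=\frac12\int_{\Omega_*}\mathsf A(\nabla\rho)\nabla v\cdot\nabla v,\qquad
\mathsf A=\begin{pmatrix}(1+\rho_z)I&-\nabla_x\rho\\-\nabla_x\rho^T&\frac{1+|\nabla_x\rho|^2}{1+\rho_z}\end{pmatrix},$$
over $E\psi+\dot H_0^1$, and the minimum is $K(U)$. The matrix $\mathsf A$ is uniformly elliptic and bounded in $C^\varepsilon$. By the Lax–Milgram theorem, $\nabla v\in L^2$ and $\mathcal E$ depend smoothly on $U$ in a neighbourhood of $\mathcal B$ in $(H^1\cap W^{1,\infty})\times H^{1/2}$.

**Step 2: the derivative of the minimizer.** Let $U\in\mathcal B$. The $C^{1+\varepsilon}$ Schauder estimates for divergence-form equations [GT, §8.11] give
$$\|\nabla v\|_{C^\varepsilon(\Pi)}\le C.\tag{5.5}$$
Let $\dot v$ be the derivative of $v$ in a direction $\dot U=(\zeta,\varphi)$. Its trace is $\varphi$, and it is the variational solution of
$$\operatorname{div}(\mathsf A\nabla\dot v)=-\operatorname{div}\big(\mathsf A'(\nabla\rho)[\nabla E\zeta]\,\nabla v\big).$$
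Test this equation with $\dot v-E\varphi$, and use (5.4) and (5.5). This gives
$$\|\nabla\dot v\|_{L^2(\Omega_*)}\lesssim\|\zeta\|_{H^{1/2}}+\|\varphi\|_{H^{1/2}}.\tag{5.6}$$

We also claim that
$$\|\nabla\dot v\|_{L^2_zL^\infty_x(\Pi)}\lesssim\|\dot U\|_Y.\tag{5.7}$$
By linearity we may treat $(\zeta,0)$ and $(0,\varphi)$ separately.

For $(\zeta,0)$, the source is the divergence of a field whose $C^\varepsilon$ norm is $O(\|\zeta\|_{C^{1+\varepsilon}})$. The $L^2$ norm of $\dot v$ on $\mathbb R^d\times(-h_0,0)$ is controlled by (5.6) and Poincaré's inequality. So the Schauder estimates bound $\nabla\dot v$ in $L^\infty(\Pi)$.

For $(0,\varphi)$, write $\dot v=\sum_j\dot v_j$, where $\dot v_j$ corresponds to $(0,\Delta_j\varphi)$. Truncation gives $|\dot v_j|\le\|\Delta_j\varphi\|_{L^\infty}$. The interior and boundary Schauder estimates then give, on $\Pi$,
$$|\nabla\dot v_j(x,z)|\lesssim\min\big(|z|^{-1},2^{j(1+\varepsilon)}\big)\|\Delta_j\varphi\|_{L^\infty}.$$
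The $L^2_z$ norm of the right side is at most
$$C2^{j(1+\varepsilon)/2}\|\Delta_j\varphi\|_{L^\infty}\lesssim2^{-j\varepsilon/2}\|\varphi\|_{C^{1/2+\varepsilon}}.$$
Summing in $j$ proves (5.7).

**Step 3: three derivatives of the energy.** Write $K=L\circ\mathcal Z$, where $\mathcal Z(U)=(\eta,v)$. The trace of $v$ is linear in $U$, so $d^2\mathcal Z$ and $d^3\mathcal Z$ take values in $\{0\}\times\dot H_0^1$. For $\theta\in\dot H^1_0$, the Euler–Lagrange equation and its derivative read
$$dL(\mathcal Z)(0,\theta)=0,\qquad d^2L(\mathcal Z)\big(d\mathcal Z\,\dot U,(0,\theta)\big)=0.$$
So, in the chain rule up to order three, every term containing $d^2\mathcal Z$ or $d^3\mathcal Z$ vanishes. That is,
$$d^kK(U)(\dot U_1,\dots,\dot U_k)=d^kL(\eta,v)\big((\zeta_1,\dot v_1),\dots,(\zeta_k,\dot v_k)\big),\qquad k\le3.\tag{5.8}$$

For $k=1$, changing variables back gives
$$dK(U)\dot U=\int\varphi\,G(\eta)\psi\,dx+\int_{\Omega(\eta)}\big(\tfrac12|\nabla\phi|^2e_y-\partial_y\phi\,\nabla\phi\big)\cdot\nabla(E\zeta\circ\Phi^{-1}).$$
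The vector field in parentheses is divergence free and continuous up to the surface. So the last integral equals $\int\zeta\big(\frac12(|V|^2+B^2)-B\,G(\eta)\psi\big)dx$. We recover Zakharov's form of (1.1):
$$\partial_tU=\mathsf J\,\mathcal E'(U),\qquad\mathsf J(a,b)=(b,-a),$$
where $\mathcal E'$ is the gradient for the $L^2\times L^2$ pairing.

Write $\|\cdot\|_{\rm low}$ for the norm of $H^{-1}\times H^{-1}$. We claim that, for $U\in\mathcal B$,
$$|d^2\mathcal E(U)(\dot U_1,\dot U_2)|\le C\|\dot U_1\|_X\|\dot U_2\|_X,\tag{5.9}$$
$$d^2\mathcal E(U)(\dot U,\dot U)\ge c\|\dot U\|_X^2-C\|\dot U\|_{\rm low}^2,\tag{5.10}$$
$$|d^3\mathcal E(U)(\dot U_1,\dot U,\dot U)|\le C\|\dot U_1\|_Y\|\dot U\|_X^2.\tag{5.11}$$

For $k=2,3$, every term of (5.8) that contains $\nabla v$ also contains a factor $\nabla E\zeta_i$. Such a term is supported in $\Pi$, where (5.5) applies. So (5.9) follows from (5.4) and (5.6).

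For the same reason, and by the uniform convexity of $\sqrt{1+|\cdot|^2}$ on bounded sets,
$$d^2\mathcal E(U)(\dot U,\dot U)\ge c\|\nabla\dot v\|_{L^2}^2+c\|\nabla\zeta\|_{L^2}^2-C\|\zeta\|^2_{H^{1/2}}.$$
The trace inequality $\|\varphi\|_{H^{1/2}}\lesssim\|\nabla\dot v\|_{L^2(\Pi)}+\|\varphi\|_{L^2}$ and interpolation now give (5.10).

For (5.11), the area term contributes $O(\|\nabla\zeta_1\|_{L^\infty}\|\nabla\zeta\|_{L^2}^2)$. Since $L$ is quadratic in $v$, each term of $d^3L$ contains a factor $\nabla E\zeta_1$ or $\nabla E\zeta$. With $e=|\nabla E\zeta|+|\nabla\dot v|$, it follows that
$$\begin{aligned}|d^3K(U)(\dot U_1,\dot U,\dot U)|&\lesssim\int_\Pi\big(|\nabla E\zeta_1|\,e^2+|\nabla\dot v_1|\,|\nabla E\zeta|\,e\big)\\
&\le\|\nabla E\zeta_1\|_{L^\infty}\|e\|_{L^2}^2+\|\nabla\dot v_1\|_{L^2_zL^\infty_x(\Pi)}\|\nabla E\zeta\|_{L^\infty_zL^2_x}\|e\|_{L^2}.\end{aligned}$$
Now (5.4), (5.6) and (5.7) give (5.11).

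**Step 4: the relative energy.** Let $R=U_2-U_1$ and
$$\mathcal R=\mathcal E(U_2)-\mathcal E(U_1)-\langle\mathcal E'(U_1),R\rangle .$$
The set $\mathcal B$ is convex. So Taylor's formula, (5.9) and (5.10) give, for a large constant $C_1$,
$$\mathcal R+C_1\|R\|_{\rm low}^2\simeq\|R\|_X^2 .$$

Each $U_i$ is Lipschitz in time with values in $X$. By (5.9),
$$\mathcal E(U_i(t'))-\mathcal E(U_i(t))=\langle\mathcal E'(U_i(t)),U_i(t')-U_i(t)\rangle+O(|t'-t|^2).$$
Since $\mathsf J$ is skew, $\mathcal E(U_i)$ is constant in time. Likewise $\mathcal R$ is Lipschitz, and almost everywhere
$$\begin{aligned}\frac{d\mathcal R}{dt}&=-d^2\mathcal E(U_1)(\partial_tU_1,R)-\big\langle\mathcal E'(U_1),\mathsf J(\mathcal E'(U_2)-\mathcal E'(U_1))\big\rangle\\
&=\big\langle\partial_tU_1,\mathcal E'(U_2)-\mathcal E'(U_1)\big\rangle-d^2\mathcal E(U_1)(\partial_tU_1,R)\\
&=\int_0^1(1-\lambda)\,d^3\mathcal E(U_1+\lambda R)(\partial_tU_1,R,R)\,d\lambda .\end{aligned}$$
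By (5.11), this is $O(\|\partial_tU_1\|_Y\|R\|_X^2)$.

Finally, (5.9) and duality give
$$\|\partial_tR\|_{\rm low}=\|\mathcal E'(U_2)-\mathcal E'(U_1)\|_{\rm low}\lesssim\|R\|_X.\tag{5.12}$$
Apply Gronwall's inequality to $\mathcal R+C_1\|R\|^2_{\rm low}$, and use (5.3). ∎

## 6. Proof of Theorem B

### 6.1. Quoted results on smooth solutions

Let $U$ be a smooth solution on $[0,T]$, $T\le1$, with depth $h_0$. Put
$$M=\|U\|_{L^\infty\mathcal H^s},\qquad Z=\|U\|_{L^2\mathcal C^{2+\varepsilon}}.$$
The following facts hold for every $s>\frac32+\frac d2$ and do not rely on Strichartz estimates. Statement numbers refer to the arXiv versions.

**(R1) Existence and continuation** ([ABZ1]; [PN1, Theorem 1.3]). Data in $H^\infty\times H^\infty$ with positive depth give a smooth solution. It can be continued as long as $M$, $Z$ and the inverse of the depth stay bounded.

**(R2) Energy estimate** ([PN1, Theorem 1.1]). There is a nondecreasing function $\mathcal F$, depending only on $d,s,\varepsilon,h_0$, such that
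$$M\le\mathcal F\big(\|U(0)\|_s+T\mathcal F(M)+T^{1/2}Z\big).$$

**(R3) Tame estimate** ([PN1, Remark 1.4(2) and Section 4]). We have
$$\|U\|_{L^\infty\mathcal H^{s+1}}\le C(M,Z)\big(1+\|U(0)\|_{s+1}\big).$$
We use this only for continuity in $\mathcal H^s$.

**(R4) Paradifferential reduction** ([PN1], restated as [PN2, Theorem 2.1]). The function
$$u=T_{\mathsf p+\mathsf p'}\eta+iT_{\mathsf q}(\psi-T_B\eta)$$
satisfies
$$\partial_tu+T_V\cdot\nabla u+iT_\gamma u=f-iT_\omega u,\qquad\|f(t)\|_{H^s}\le C(M)\big(1+\|U(t)\|_{\mathcal C^{2+\varepsilon}}\big).$$
Here $\mathsf p$ and $\mathsf q$ are positive smooth functions of $(\nabla\eta,\xi)$ for $\xi\neq0$. They are even in $\xi$ and homogeneous of degrees $\frac12$ and $0$. The symbols $\mathsf p'$ and $\omega$ have orders $-\frac12$ and $\frac12$, with $L^\infty_x$ seminorms controlled by $\|\eta\|_{W^{2,\infty}}$.

### 6.2. Uniform bounds

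By (5.2) and the equation $\partial_t\eta=G(\eta)\psi$, hypothesis (1.2) holds with $A=C(M,Z)$. Also $\|u\|_{H^s}+\|T_\omega u\|_{H^{s-1/2}}\le C(M)$.

Given $r<s-\frac d2+\mu_d$, choose an admissible pair with $p>2$ and $r<s-\frac d2+\frac1p$. Theorem A and (R4) give $\|u\|_{L^pC^r}\le C_r(M,Z)$.

We now return to $U$. The function $u-T_{\mathsf p}\eta-iT_{\mathsf q}\psi$ is bounded by $C(M)$ in $H^{s+1/2}\subset C^r$. The functions $T_{\mathsf p}\eta$ and $T_{\mathsf q}\psi$ are real, so each is bounded in $L^pC^r$. By symbolic calculus,
$$U-\big(T_{1/\mathsf p}T_{\mathsf p}\eta,\ T_{1/\mathsf q}T_{\mathsf q}\psi\big)$$
is bounded by $C(M)$ in $\mathcal H^{s+1}\subset\mathcal C^r$. So $U$ is bounded in $L^p\mathcal C^r$, and Hölder's inequality yields
$$\|U\|_{L^2\mathcal C^r}\le T^{1/2-1/p}\,C_r(M,Z).\tag{6.1}$$

Take smooth data with $\|U(0)\|_s\le M_0$ and depth $2h_0$. Put $M_1=M_0+\mathcal F(M_0+1)$. Suppose that, on $[0,T]$,
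$$M\le2M_1,\qquad Z\le1,\qquad\sup_t\|\eta(t)-\eta(0)\|_{L^\infty}\le h_0 .$$
If $T$ is small in terms of $M_0$ and $h_0$, each of these bounds improves by a factor of two. This follows respectively from (R2), from (6.1) with $r=2+\varepsilon$, and from (5.1).

By continuity and (R1), the solution exists and obeys these bounds on an interval $[0,T]$ that depends only on $M_0$ and $h_0$.

### 6.3. Existence

Let $U_0\in\mathcal D$. For $k\ge k_0(M_0,h_0)$, the datum $S_kU_0$ has depth $2h_0$. Let $U^k$ be the corresponding smooth solution on $[0,T]$.

Take $\delta$ from Proposition 5.1 with $M=2M_1$. By (5.1), after decreasing $T$ and increasing $k_0$, we have
$$\|\eta^k(t)-\eta_0\|_{W^{1,\infty}}\le\delta/2\qquad(0\le t\le T).$$
Both choices are uniform over $\mathcal D$.

Define the square-summable sequence
$$c_k=2^{-k}+\sum_j2^{-|j-k|}\|\Delta_jU_0\|_s .$$
By (R3), and by Proposition 5.1 with $\eta_*=\eta_0$,
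$$\|U^k\|_{L^\infty\mathcal H^{s+1}}\lesssim2^kc_k,\qquad\|U^{k+1}-U^k\|_{L^\infty X}\lesssim2^{-k(s-1/2)}c_k .$$
Since $X=\mathcal H^{1/2}$ and $s-\frac12\ge1$, it follows that $\|\Delta_j(U^{k+1}-U^k)\|_{L^\infty\mathcal H^s}\lesssim2^{-|j-k|}c_k$.

By Young's inequality for sequences, $U^k$ converges in $C([0,T];\mathcal H^s)$ to a limit $U$, and
$$\|U-U^n\|_{L^\infty\mathcal H^s}\lesssim\Big(\sum_{k\ge n}c_k^2\Big)^{1/2}.\tag{6.2}$$
The bound on $\mathcal E'$ in (5.12) holds for any two points of $\mathcal B$. So we can pass to the limit in the equation, and $U$ solves (1.1). The depth bound passes to the limit, and so does (6.1), by Fatou's lemma. This proves (1).

### 6.4. Unconditional uniqueness

Let $U'$ be any solution in $L^\infty\mathcal H^s$ with datum $U_0$. Both $U$ and $U'$ are continuous in $X$. So there is a largest $t_0$ in their common interval such that they agree on $[0,t_0]$.

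Suppose $t_0$ is not the right endpoint. Use Proposition 5.1 with $\eta_*=\eta(t_0)$, and with $M$ large enough to bound $U'$ and all the $U^k$. By (5.1) and (6.2), there is $\tau>0$ such that $U'$ and all $U^k$ with $k$ large take values in $\mathcal B$ on $[t_0,t_0+\tau]$. On this interval,
$$\|U'(t)-U^k(t)\|_X\le C\|U(t_0)-U^k(t_0)\|_X\longrightarrow0,$$
with $C$ independent of $k$. So $U'=U$ there, a contradiction. This proves (2).

### 6.5. Dependence on the data

Let $U_0,U_0'\in\mathcal D$. If $\|\eta_0-\eta_0'\|_{W^{1,\infty}}\le\delta/2$, then Proposition 5.1 with $\eta_*=\eta_0$ gives
$$\|U^n-U'^n\|_{L^\infty X}\le C\|U_0-U_0'\|_X .\tag{6.3}$$
Otherwise, interpolation between $H^1$ and $H^{s+1/2}$ bounds $\|U_0-U_0'\|_X$ from below, and (6.3) follows from the uniform bounds. Letting $n\to\infty$ proves the Lipschitz assertion.

For fixed $n$, interpolating (6.3) with the $\mathcal H^{s+1}$ bound shows that $U_0\mapsto U^n$ is continuous into $C([0,T];\mathcal H^s)$. The map $U_0\mapsto(c_k)$ is continuous into $\ell^2$. So the right side of (6.2) tends to zero uniformly on compact subsets of $\mathcal D$. Therefore $U_0\mapsto U$ is continuous, which proves (3). ∎
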